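# Transcendental F-signatures in every characteristic, and a half-line of Hilbert–Kunz multiplicities

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every prime $p$ we construct a polynomial over $\mathbb F_p$ that defines a strongly $F$-regular hypersurface with transcendental $F$-signature. This settles the rationality problem for the $F$-signature in odd characteristic. We also show that the $F$-signatures of complete hypersurfaces of one fixed dimension span $\mathbb R$ over $\mathbb Q$, and that every sufficiently large real number is the Hilbert–Kunz multiplicity of a reduced hypersurface.

## 1. Introduction

The $F$-signature $s(R)$ of a local ring of characteristic $p$ measures the asymptotic proportion of free summands in its Frobenius pushforwards [HL, Tu]. Whether it is always rational was a long-standing question; see for example [Ca, Question 2.1.16]. The best previous results on the values of $s$ and of the Hilbert–Kunz multiplicity $e_{\rm HK}$ are the following.

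- Brenner [Br] constructed irrational Hilbert–Kunz multiplicities.
- Das, Landsittel and Pham [DLP] constructed a primary ideal with transcendental Hilbert–Kunz multiplicity over every uncountable algebraically closed field of odd characteristic.
- Truong [Tr] proved Monsky's conjecture [M08] on the nodal cubic in characteristic two. This makes Tucker's conditional irrational $F$-signature [Tu] unconditional. It also gives an explicit seven-dimensional hypersurface over $\mathbb F_2$ for which $s$ and $e_{\rm HK}$ are transcendental.

Truong's results are specific to $p=2$. To my knowledge, no irrational $F$-signature was known in any odd characteristic. Nor was it known, in any characteristic, whether either invariant takes uncountably many values.

Let $p$ be any prime.

**Theorem A.** *There is a polynomial $f\in\mathbb F_p[x_1,\dots,x_n]$ such that the local ring of $f=0$ at the origin is strongly $F$-regular and has transcendental $F$-signature. There is also a polynomial for which this local ring is normal and has transcendental Hilbert–Kunz multiplicity.*

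**Theorem B.** *There is an $n=n(p)$ such that the $F$-signatures of the strongly $F$-regular rings $\mathbb F_p[[x_1,\dots,x_n]]/(f)$ span $\mathbb R$ over $\mathbb Q$. In particular, they include continuum many algebraically independent numbers.*

**Theorem C.** *There are $n=n(p)$ and $C=C(p)$ such that every real number $\ge C$ is the Hilbert–Kunz multiplicity of a reduced ring $\mathbb F_p[[x_1,\dots,x_n]]/(f)$.*

The dimensions are large, and the proof of Theorem A produces a finite list of polynomials at least one of which works. Theorems B and C require power series, since there are only countably many polynomials.

**Method.** The key idea of [DLP] is to write Frobenius colengths as lattice sums of cohomology dimensions of line bundles, using split projective bundles and Frobenius pullbacks of pencils. There the sums are replaced by their leading integrals. We keep them exact.

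In §5, on products of an abelian surface, such sums count the solutions of a Pell equation. In §6, on a nodal curve, they read the digits of a $p$-adic integer. This information is of lower order and disappears in the usual limits. Sections 2–4 move it into the leading term of other hypersurfaces.

We also use the Jordan block calculus of Han and Monsky [HM], Monsky's suspension $uv-F$ [M08], and Brenner's strategy of passing from sheaf cohomology to modules and then to ideals [Br]. Encoding an arbitrary digit sequence in a normalized rank is analogous to Austin's construction for von Neumann dimensions [Au].

**Conventions.** We write $k=\mathbb F_p$. The letters $q,Q,P$ denote powers of $p$. *Rank* means the $k$-dimension of the image, except for free modules. For $S=k[[x_1,\dots,x_n]]$ with maximal ideal $\mathfrak m$, and $0\neq f\in\mathfrak m$, put
$$A_q=S/\mathfrak m^{[q]},\qquad r_f(a,q)=\dim_k f^aA_q .$$
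We have $f^qA_q=0$. Flatness of Frobenius gives
$$r_f(Qa,Qq)=Q^n\,r_f(a,q). \tag{1}$$
If $f$ and $g$ are in disjoint sets of variables, then $r_{fg}=r_fr_g$. The invariants of $S/(f)$ are given by the standard formulas (see [CZ])
$$e_{\rm HK}(f)=\lim_{q\to\infty}\frac{q^n-r_f(1,q)}{q^{n-1}},\qquad s(f)=\lim_{q\to\infty}\frac{r_f(q-1,q)}{q^{n-1}}.$$
Both invariants are unchanged by completion. A reduced $F$-finite local ring is strongly $F$-regular exactly when its $F$-signature is positive [AL].

## 2. Values of generating series are invariants

**Lemma 2.1.** *Let $A$ be a commutative $k$-algebra, let $F\in A$ satisfy $F^q=0$, and let $1\le m\le q$. The ideal generated by $(T-F)^{q-1}$ in $A[T]/(T^m)$ is isomorphic to $F^{q-m}A$ as an $A$-module.*

*Proof.* The generator is killed by $T-F$, so the ideal consists of its $A$-multiples. Modulo $T^m$, the generator $\sum_{i<q}T^iF^{q-1-i}$ is $F^{q-m}$ times a monic polynomial of degree $m-1$. ∎

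Write $\delta_i=k[T]/(T^i)$ for a Jordan block, and put
$$G=\xi^{p+1}+\zeta^{p+1}.$$

**Lemma 2.2.** *With $T$ acting as $G$,*
$$k[\xi,\zeta]/(\xi^q,\zeta^q)\ \cong\ \delta_1\oplus\bigoplus_{1\le Q<q}\delta_Q^{\oplus(p^2-1)Q}.$$

*Proof.* Let $V_m=k[\xi]/(\xi^m)$, with $T$ acting as $\xi^{p+1}$. Let $T$ act on tensor products as $T\otimes1+1\otimes T$. The module in question is $V_q\otimes V_q$.

We work over the Hopf algebra $k[T]/(T^q)$. The tensor product of a free module with any module is free. In a short exact sequence with free middle term, the nonfree blocks of the two ends correspond under $\delta_i\leftrightarrow\delta_{q-i}$.

The sequence
$$0\to V_q\xrightarrow{\ \xi^{pq}\ }V_{(p+1)q}\to V_{pq}\to0$$
has free middle term. Tensor it first with $V_q$ and then with $V_{pq}$. Both $V_q\otimes V_q$ and $V_{pq}\otimes V_{pq}$ then correspond to $V_q\otimes V_{pq}$, so they have the same nonfree blocks. Counting dimensions gives
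$$V_{pq}\otimes V_{pq}\cong (V_q\otimes V_q)\oplus\delta_q^{\oplus(p^2-1)q}.$$
The lemma follows by induction from $q=1$. ∎

For $0\ne f\in\mathfrak m$ put $\widehat f=f+G$, where $\xi,\zeta$ are two new variables. The singular locus of $\widehat f=0$ lies in $V(\xi,\zeta,f)$, which has codimension two in the hypersurface. So the hypersurface is normal.

**Proposition 2.3.** *If $f$ is a series in $n$ variables, then*
$$e_{\rm HK}(\widehat f\,)=(p^2-1)\sum_{P>1}\frac{P^n-r_f(1,P)}{P^{n+1}},\qquad s(\widehat f\,)=(p^2-1)\sum_{P>1}\frac{r_f(P-1,P)}{P^{n+1}}.$$

*Proof.* By Lemma 2.2, multiplication by $\widehat f$ at level $q$ is a direct sum of operators $T+f$ on modules $A_q[T]/(T^Q)$. Put $P=q/Q$.

The cokernel of $T+f$ is $A_q/(f^Q)$. By (1), its dimension is $Q^n(P^n-r_f(1,P))$. By Lemma 2.1 and (1), the rank of $(T+f)^{q-1}$ is $r_f(q-Q,q)=Q^nr_f(P-1,P)$.

Sum with multiplicities $(p^2-1)Q$, divide by $q^{n+1}$, and let $q\to\infty$. The one extra block $\delta_1$ contributes at most $1/q$. ∎

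## 3. From Hilbert–Kunz functions to splitting numbers

Put $d=p^2$. Given $f$ in $n$ variables, introduce nine new variables $w,\xi,\zeta,u_1,v_1,u_2,v_2,u_3,v_3$. For the six pairs $i\ne j$ in $\{1,d,pd\}$, define
$$h_{ij}=\bigl(u_1v_1-f\cdot(wG)^{d-1}\bigr)\,(u_2v_2-w^i)\,(u_3v_3-G^j).$$

**Proposition 3.1.** *There are rational numbers $c_{ij}$, depending only on $p$, such that*
$$r_f(1,q)=\sum_{i\neq j}c_{ij}\,r_{h_{ij}}(q-1,q)\qquad\text{for all }q\ge p^3.$$

*Proof.* Let $A$ be a finite-dimensional commutative $k$-algebra, and let $F\in A$ satisfy $F^q=0$. Grade $A[u,v]/(u^q,v^q)$ by $\deg u=1$ and $\deg v=-1$. For $|a|<q$, the part of degree $a$ is $A[T]/(T^{q-|a|})$ with $T=uv$. By Lemma 2.1, the image of $(uv-F)^{q-1}$ is isomorphic to $\bigoplus_{a\in\mathbb Z}F^{|a|}A$ as an $A$-module.

Apply this three times. Omitting the argument $q$ on the right, we get
$$r_{h_{ij}}(q-1,q)=\sum_{a,b,c\in\mathbb Z}r_f(|a|)\;r_w\bigl((d-1)|a|+i|b|\bigr)\;r_G\bigl((d-1)|a|+j|c|\bigr). \tag{2}$$

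We now find a linear combination in which only $a=\pm1$ survives. Put $\rho_i(m)=\bar m(i-\bar m)$, where $\bar m\in[0,i)$ is the residue of $m$ modulo $i$. This function is even and $i$-periodic. Summing an arithmetic progression gives
$$i\sum_{b\in\mathbb Z}\max(m-i|b|,0)=m^2+\rho_i(m)\qquad(m\ge0).$$
Hence, for $g\in\{w,G\}$ and $a\ge0$,
$$U_{g,i}(a):=i\sum_{b\in\mathbb Z}r_g(a+i|b|)-\sum_{b\in\mathbb Z}r_g(a+|b|)=\sum_{m>a}\rho_i(m-a),$$
where $m$ runs over the sizes of the Jordan blocks of $g$, with multiplicity.

The element $w$ has one block, of size $q$. So for $i\in\{d,pd\}$ and $a<q$ we have $U_{w,i}(a)=\rho_i(a)$. The blocks of $G$ have sizes $Q<q$, with multiplicities $\mu_Q>0$ independent of $q$. Therefore the function $D=U_{w,d}\,U_{G,pd}-U_{w,pd}\,U_{G,d}$ satisfies
$$D(a)=\sum_{a<Q<q}\mu_Q\bigl[\rho_d(a)\rho_{pd}(Q-a)-\rho_{pd}(a)\rho_d(Q-a)\bigr].$$

Every term with $Q\ge pd$ vanishes, by evenness and periodicity. Thus $D(a)=0$ for $a\ge d$. Also $D(0)=0$. At $a=d-1$ only $Q=d$ contributes, and
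$$D(d-1)=-\mu_d\,d(d-1)(d-2)(p-1)\ne0.$$
Since $2(d-1)\ge d$, we conclude that
$$\sum_{a\in\mathbb Z}r_f(|a|)\,D\bigl((d-1)|a|\bigr)=2D(d-1)\,r_f(1).$$
Expanding the definition of $D$ writes the left side as an integer combination of the sums (2). The two terms with $(i,j)=(1,1)$ cancel. ∎

For an integer $N\ge n+1$, put
$$Z_N(f)=\sum_{q>1}q^{-N}\,r_f(1,q).$$

**Corollary 3.2.**

1. *For $N\ge n+10$, the number $Z_N(f)$ is a rational linear combination of $1$ and the $F$-signatures of six normal hypersurfaces in $N+1$ variables.*
2. *For $N\ge n+1$, it is a rational linear combination of $1$ and Hilbert–Kunz multiplicities of normal hypersurfaces.*

*If $f$ is a polynomial, these hypersurfaces are defined by polynomials.*

*Proof.* (1) Multiply each $h_{ij}$ by the product of $N-n-10$ new variables. This does not change $r_{h_{ij}}(q-1,q)$. Now apply Propositions 2.3 and 3.1. The terms with $q<p^3$ are rational.

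(2) The case $N=n+1$ is Proposition 2.3. For a new variable $w$ we have $r_{fw}(1,q)=(q-1)r_f(1,q)$. So $Z_N(f)=Z_{N-1}(f)-Z_N(fw)$, and we induct on $N-n$. ∎

## 4. From modules to hypersurfaces

Let $\Phi=(\Phi_{ij})$ be a matrix over $S[[\eta]]$ with $m$ rows. Assume that some entry equals $1$. Replacing $\Phi$ by $\operatorname{diag}(\Phi,1)$ arranges this without changing the cokernel.

Introduce variables $X_i,Y_j,Z_{ij}$, and let $\sigma$ be their product. For a squarefree monomial $\mu$ in these variables, put $\mu^*=\sigma/\mu$. With one more variable $w$, define
$$g=\sum_{i,j}(X_iY_jZ_{ij})^*,\qquad H_\Phi=g\cdot\sum_{i,j}\Phi_{ij}Z_{ij},\qquad f_\Phi=w^2(w-\eta\sigma)\,H_\Phi .$$
We regard $H_\Phi$ as a series in $x,\eta,X,Y,Z$ only. Put $\bar A=A_q[\eta]/(\eta^2)$.

**Proposition 4.1.** *For $q\ge3$,*
$$r_{f_\Phi}(1,q)=(q-3)\,r_{H_\Phi}(1,q)+4(m+1)q^n-2\dim_k\bigl(\operatorname{coker}\Phi\otimes\bar A\bigr).$$

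*Proof.* Let $A'$ be the quotient of $k[[x,\eta,X,Y,Z]]$ by the $q$th powers of the variables, and put $\tau=\eta\sigma$. The image of $w^2(w-\tau)$ on $A'[w]/(w^q)$ is isomorphic to the image of $w-\tau$ on $A'[w]/(w^{q-2})$.

The latter module has an $A'$-basis consisting of the $w^i$ with $i<q-3$ and the polynomial $(w^{q-2}-\tau^{q-2})/(w-\tau)$. Multiplication by $w-\tau$ sends these to monic polynomials of degrees $1,\dots,q-3$ and to $-\tau^{q-2}$. So the image is isomorphic to
$$(A')^{q-3}\oplus\tau^{q-2}A'.$$
On the first summand, $H_\Phi$ has rank $(q-3)r_{H_\Phi}(1,q)$. The second summand is isomorphic to $\bar A\otimes_k B$, where $B$ is $k[X,Y,Z]$ modulo the squares of the variables.

It remains to find the rank of $\sum\Phi_{ij}Z_{ij}$ on $\bar A\otimes gB$. The graded space $gB$ has the following basis, listed by degree:
$$g;\qquad X_ig,\ Y_jg,\ Z_{ij}g;\qquad X_i^*,\ Y_j^*,\ Z_{ij}^*;\qquad \sigma.$$
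The operator acts by
$$g\mapsto\sum_{i,j}\Phi_{ij}Z_{ij}g,\qquad X_ig\mapsto\sum_j\Phi_{ij}Y_j^*,\qquad Y_jg\mapsto\sum_i\Phi_{ij}X_i^*,\qquad Z_{ij}^*\mapsto\Phi_{ij}\sigma,$$
and it kills the other basis elements.

Since some entry of $\Phi$ is $1$, the first and last maps each have rank $\dim\bar A=2q^n$. The middle two maps are $\Phi^{\mathsf T}$ and $\Phi$. They have equal rank, because $\bar A$ is isomorphic to its $k$-dual as a module. This common rank is $2mq^n-\dim(\operatorname{coker}\Phi\otimes\bar A)$. Adding the ranks gives the formula. ∎

## 5. Lattice sums and the proof of Theorem A

Let $\mathcal H$ be the space of functions of $q$ that agree, for all large $q$, with a finite sum
$$\sum_i c_i\,q^{m_i}\dim_k\bigl(M_i/\mathfrak m^{[q]}M_i\bigr),\qquad c_i\in\mathbb Q,\ m_i\in\mathbb Z.$$
Here each $M_i$ is a finitely generated module over a polynomial ring over $k$, and $\mathfrak m$ is the ideal of the variables.

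**Proposition 5.1.** *Let $\varphi\in\mathcal H$ be rational-valued. For all large $N$, the number $\sum_{q>1}\varphi(q)q^{-N}$ is a rational linear combination of $F$-signatures of normal hypersurfaces defined by polynomials. The same holds with Hilbert–Kunz multiplicities.*

*Proof.* Apply Proposition 4.1 to a presentation matrix of each $M_i$. These matrices do not involve $\eta$, so the last dimension in the formula is $2\dim M_i/\mathfrak m^{[q]}M_i$. Hence, for large $q$, the function $\varphi$ is a $\mathbb Q[q,q^{-1}]$-linear combination of $1$ and functions $r_f(1,q)$ with $f$ a polynomial. Now apply Corollary 3.2, noting that $1=s(x_1)=e_{\rm HK}(x_1)$. ∎

### 5.1. Cohomology dimensions lie in $\mathcal H$

Let $R$ be a standard graded $k$-algebra with generators $x_1,\dots,x_n$ of degree one. Let $M$ be a finitely generated graded $R$-module, and put
$$M^{(b)}=M/(x_1^{bq},\dots,x_n^{bq})M.$$
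For a matrix $\Psi$, let $\Psi^{[q]}$ be its entrywise $q$th power.

**Lemma 5.2.** *For fixed $b\ge1$ and a fixed matrix $\Psi$ over $R$, the rank of $\Psi^{[q]}$ acting on $M^{(b)}$ belongs to $\mathcal H$.*

*Proof.* The module $M$ is finite over a polynomial ring whose variables act as the $x_i^b$. So $\dim M^{(b)}\in\mathcal H$.

Suppose $\Psi$ has $m$ rows. Let $I\subset R[T_1,\dots,T_m]$ be generated by all $x_i^b$, all $T_iT_j$, and all $\sum_i\Psi_{ij}T_i$. Then $M[T]$ is finite over a polynomial ring whose variables act as these generators. So $\dim M[T]/I^{[q]}M[T]\in\mathcal H$.

Sorting the $T$-exponents modulo $q$ shows that this quotient is a direct sum of $q^m$ copies of $M^{(b)}\oplus\operatorname{coker}(\Psi^{[q]}\text{ on }M^{(b)})$. The lemma follows. ∎

**Lemma 5.3.** *Let $K=(K'\xrightarrow{\partial'}K^0\xrightarrow{\partial}K'')$ be a complex of finitely generated graded free $R$-modules, and let $K_q$ be its pullback by the $q$th power Frobenius. Suppose that the middle cohomology $H(K_q\otimes M)$ is concentrated in degree zero for every $q$. Then its dimension belongs to $\mathcal H$.*

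*Proof.* Choose an integer $c$ such that $M$ and the three free modules have their generators in degrees within $[-c,c]$. Then $K_q\otimes M^{(a)}$ agrees with $K_q\otimes M$ in degrees below $(a-2c)q$, and it vanishes in degrees above $(na+2c)q$.

Take $a=2c+1$ and $b=na+4c+1$, and consider
$$H(K_q\otimes M^{(b)})\longrightarrow H(K_q\otimes M^{(a)}).$$
In degrees $\le0$ this is the identity of $H(K_q\otimes M)$. In positive degrees up to $(na+2c)q$ the source vanishes, and in higher degrees the target vanishes. So the image is isomorphic to $H(K_q\otimes M)$.

Put $\Psi=(\partial'\mid x_1^a\,\mathrm{Id}\mid\dots\mid x_n^a\,\mathrm{Id})$, and let all matrices act on $M^{(b)}$. The same image is $(\ker\partial^{[q]}+\operatorname{im}\Psi^{[q]})/\operatorname{im}\Psi^{[q]}$. Its dimension is
$$\operatorname{rank}\begin{pmatrix}\partial&0\\ \mathrm{Id}&\Psi\end{pmatrix}^{[q]}-\operatorname{rank}\partial^{[q]}-\operatorname{rank}\Psi^{[q]},$$
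which lies in $\mathcal H$ by Lemma 5.2. ∎

**Proposition 5.4.** *Let $X$ be a smooth projective variety over $k$, and let $E,L$ be line bundles on $X$. Then $q\mapsto h^i(X,E\otimes L^q)$ belongs to $\mathcal H$ for every $i$.*

*Proof.* Let $\nu=\dim X$, assume $0\le i\le\nu$, and put $j=\nu+2$. Define
$$Y=X\times\mathbb P^{2\nu+3}\times\mathbb P^1,\qquad E'=E\boxtimes\Omega^j\boxtimes\mathcal O(-1),\qquad V=L\boxtimes\mathcal O\boxtimes\mathcal O(1).$$
Let $\mathcal O_Y(1)$ be a high power of an exterior product of very ample line bundles. Then
$$H^l(Y,E'(m))=0\qquad\text{for }0<l<\dim Y\text{ and all }m\in\mathbb Z. \tag{3}$$
For $m\ne0$ this follows from Serre vanishing and duality. For $m=0$ it holds because of the factor $\mathcal O(-1)$.

Let $R$ be the homogeneous coordinate ring of $Y$. Let $M=\bigoplus_mH^0(Y,E'(m))$, a finitely generated $R$-module. Dualize a graded free resolution of a module whose sheaf is $V^{-1}$. This gives a complex $K^0\to K^1\to\cdots$ of graded free modules whose sheafification is a locally split resolution of $V$. It stays exact after Frobenius pullback and tensoring with $E'$. By (3),
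$$H^l(K_q\otimes M)=\bigoplus_{m\in\mathbb Z}H^l\bigl(Y,V^q\otimes E'(m)\bigr)\qquad(l<\dim Y).$$

Take $l=i+j$, so that $\nu+2\le l\le2\nu+2$. By Bott's formula, which holds over any field, a nonzero twist of $\Omega^j$ has cohomology only in degrees $0$ and $2\nu+3$. The Künneth formula therefore kills all summands with $m\ne0$.

The only cohomology of $\Omega^j$ itself is $h^j=1$. So the summand with $m=0$ is
$$H^i(X,E\otimes L^q)\otimes H^0(\mathbb P^1,\mathcal O(q-1)).$$
Lemma 5.3 gives $q\,h^i(X,E\otimes L^q)\in\mathcal H$, and we divide by $q$. ∎

### 5.2. Counting solutions

**Proposition 5.5.** *Consider finitely many equations $\alpha_l(a)=\beta_l(a)^2$ in $a\in\mathbb Z^r$, where $\alpha_l,\beta_l$ are affine-linear with integer coefficients. The number of solutions in $[0,q)^r$ belongs to $\mathcal H$.*

*Proof.* Let $\mathcal A$ be the $\mathbb Q$-span of the functions on $\mathbb Z^r$ of the form
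$$a\longmapsto\sum_ih^i\bigl(X,E\otimes L_1^{a_1}\otimes\dots\otimes L_r^{a_r}\bigr),$$
where $X$ is smooth, projective and geometrically integral, and $E,L_1,\dots,L_r$ are line bundles. By the Künneth formula, $\mathcal A$ is a ring containing the constants.

Let $\pi:X'\to X$ be the fibre product of the split bundles $\mathbb P(\mathcal O\oplus L_j)$, in the quotient convention. Put $L=\mathcal O(1,\dots,1)$. Then
$$R\pi_*L^{q-1}=\bigoplus_{a\in[0,q)^r}L_1^{a_1}\otimes\dots\otimes L_r^{a_r}.$$
Apply Proposition 5.4 on $X'$ to $\pi^*E\otimes L^{-1}$ and $L$. It shows that the sum over $[0,q)^r$ of any function in $\mathcal A$ lies in $\mathcal H$. So it suffices to show that the indicator function of one equation $\Delta:=\alpha-\beta^2=0$ lies in $\mathcal A$.

Take the square of an elliptic curve over $k$. Let $F_0,F_1,F_2$ be the two axes and the diagonal. Then $F_i^2=0$ and $F_iF_j=1$ for $i\ne j$, so
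$$\chi(c_0F_0+c_1F_1+c_2F_2)=(c_0+c_2)(c_1+c_2)-c_2^2.$$
A line bundle on an abelian variety with $\chi\ne0$ has exactly one nonzero cohomology group [Mu, §16]. Hence its total cohomology has dimension $|\chi|$.

Take $c_2=2\beta$, $c_1=2-2\beta$ and $c_0=2\alpha\pm1-2\beta$. Then $\chi=2(2\Delta\pm1)$, which is never zero. Thus $|2\Delta\pm1|\in\mathcal A$. The required indicator function is
$$1-\tfrac14\bigl(|2\Delta+1|-|2\Delta-1|\bigr)^2.\qquad∎$$

### 5.3. Proof of Theorem A

Let $\varphi(q)$ be the number of $(x,y,u)\in[0,q)^3$ with $u+1=x^2$ and $2u=(2y)^2$. By Proposition 5.5, $\varphi\in\mathcal H$.

For $q>1$, it counts the nonnegative solutions of $x^2-2y^2=1$ with $x^2\le q$. These are given by $x_m+y_m\sqrt2=\epsilon^m$ for $m\ge0$, where $\epsilon=3+2\sqrt2$. Since $4x_m^2=\epsilon^{2m}+2+\epsilon^{-2m}$, we have $x_m^2\le q$ if and only if $\epsilon^{2m}<4q$. Therefore
$$\varphi(p^e)=\lceil\theta e+\theta'\rceil,\qquad \theta=\frac{\log p}{2\log\epsilon},\quad \theta'=\frac{\log4}{2\log\epsilon}.$$

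The number $\theta$ is irrational, because $\epsilon$ is an algebraic unit and $p$ is not. Hence
$$s_e=\varphi(p^{e+1})-\varphi(p^e)-\lfloor\theta\rfloor\in\{0,1\}$$
is a Sturmian sequence. Ferenczi and Mauduit [FM] proved that a real number whose expansion in an integer base $b\ge2$ is Sturmian is transcendental. Now
$$(b-1)\sum_{e\ge1}\varphi(p^e)b^{-e}-\sum_{e\ge1}s_eb^{-e}\in\mathbb Q.$$
Taking $b=p^N$ shows that $\sum_{q>1}\varphi(q)q^{-N}$ is transcendental for every $N\ge1$.

By Proposition 5.1, for large $N$ this number is a rational combination of $F$-signatures of normal hypersurfaces defined by polynomials. One of these signatures is therefore transcendental. In particular it is positive, so that hypersurface is strongly $F$-regular. The statement for $e_{\rm HK}$ follows from Proposition 5.1 in the same way. ∎

## 6. Reading digits: the proofs of Theorems B and C

### 6.1. Two pencils on a nodal curve

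Put $\Lambda=k[[t,\lambda]]$.

**Lemma 6.1.** *There is a finitely generated $\Lambda[x_0,x_1,y_0,y_1]$-module $M$ such that, for every $q$, the $\Lambda$-module $M/(x_0^q,x_1^q,y_0^q,y_1^q)M$ is the direct sum of a finite free module and*
$$\bigoplus_{\substack{j\in\mathbb Z\\ -q/p^3\le j<q/p^3}}\Lambda/\bigl(1+\lambda-(1+t)^j\bigr).$$

*Proof.* Let $\mathcal C$ be the nodal curve over $\Lambda$ obtained from $\mathbb P^1$ by identifying $(1:0)$ with $(0:1)$, and let $\nu:\mathbb P^1_\Lambda\to\mathcal C$ be the gluing map. For $n\in\mathbb Z$ and $c\in\Lambda^\times$, define a line bundle $\mathcal L(n,c)$ by
$$0\to\mathcal L(n,c)\to\nu_*\mathcal O(n)\xrightarrow{\ g\,\mapsto\, g(0,1)-c\,g(1,0)\ }\Lambda\to0 .$$
Then $\mathcal L(n,c)\otimes\mathcal L(n',c')=\mathcal L(n+n',cc')$. The long exact sequence gives
$$H^1(\mathcal L(n,c))\cong\begin{cases}0,&n>0,\\ \Lambda/(c-1),&n=0,\\ \Lambda^{-n},&n<0.\end{cases}$$
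For $n\ge2$, the bundle is generated by the two sections $X^n+cY^n$ and $X^{n-1}Y$.

Put
$$L_1=\mathcal L(2,1),\qquad L_2=\mathcal L(2p^3,1+t),\qquad E=\mathcal L\bigl(2,(1+\lambda)^{-1}\bigr).$$
The bundle $E(a,b)=E\otimes L_1^a\otimes L_2^b$ has degree $2(1+a+p^3b)$ and gluing constant $(1+t)^b/(1+\lambda)$. Let
$$M=\bigoplus_{a,b\ge0}H^0(E(a,b)).$$
The variables $x_0,x_1$ act by the two generating sections of $L_1$, and $y_0,y_1$ by those of $L_2$.

As in [DLP], we use the Frobenius pullback of the pencil sequence:
$$0\to E(a-2q,b)\to E(a-q,b)^{\oplus2}\xrightarrow{(x_0^q,\,x_1^q)}E(a,b)\to0 .$$
For $a\ge q$ and $b\ge0$ the middle term has no $H^1$. So the cokernel on global sections is $H^1(E(a-2q,b))$. The same holds for the second pencil. Thus the part of bidegree $(a,b)$ of the quotient in the lemma is:

- the free module $H^0(E(a,b))$, if $a,b<q$;
- $H^1(E(a-2q,b))$, if $b<q\le a$;
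- $H^1(E(a,b-2q))$, if $a<q\le b$;
- a quotient of $H^1(E(a-2q,b))=0$, if $a,b\ge q$.

Only finitely many of these are nonzero. The case $q=1$ and the graded Nakayama lemma show that $M$ is finitely generated.

A nonfree summand occurs exactly when the line bundle has degree zero. In the second case this means $a=2q-1-p^3b\ge q$, which gives the exponents $j=b$ with $0\le j<q/p^3$. In the third case it means $0\le a=p^3(2q-b)-1<q$, which gives the exponents $j=b-2q$ with $-q/p^3\le j<0$. ∎

### 6.2. A family indexed by $p$-adic integers

Let $\Phi(\lambda)$ be a presentation matrix of $M$ with some entry equal to $1$. For $z\in\mathbb Z_p$ the series $(1+t)^z\in k[[t]]$ is defined, and $(1+t)^z-1$ has order $p^{v(z)}$, where $v$ is the $p$-adic valuation. Put
$$\Phi_z=\Phi\bigl((1+t)^z-1+\eta\bigr).$$
This is a matrix over $S[[\eta]]$ with $S=k[[t,x_0,x_1,y_0,y_1]]$. Let $f_z=f_{\Phi_z}$ be the series of §4. Its number of variables, $n_0$, does not depend on $z$.

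**Proposition 6.2.** *Let $N\ge n_0+1$ and $B=p^{3(N-1)}$. There is a rational number $\kappa_N>0$ such that, for every $z=\sum_{l\ge0}\varepsilon_l\,p^{3l+2}$ with $\varepsilon_l\in\{0,1\}$,*
$$Z_N(f_z)-Z_N(f_0)=\kappa_N\sum_{l\ge0}\varepsilon_lB^{-l}.$$

*Proof.* The substitution $\eta\mapsto\eta+(1+t)^z-1$ is an automorphism of the power series ring, and it carries $H_{\Phi_0}$ to $H_{\Phi_z}$. So the term $r_{H_{\Phi_z}}(1,q)$ in Proposition 4.1 does not depend on $z$.

The free summand in Lemma 6.1 also contributes a length independent of $z$. The $j$th nonfree summand becomes
$$k[t,\eta]/\bigl(t^q,\ \eta^2,\ \eta+(1+t)^z-(1+t)^j\bigr),$$
which has dimension $\min(q,2p^{v(z-j)})$. Put
$$W_q(z)=\sum_{-q/p^3\le j<q/p^3}\min\bigl(q,\,2p^{v(z-j)}\bigr).$$
For $q\ge3$, Proposition 4.1 gives
$$r_{f_z}(1,q)-r_{f_0}(1,q)=2\bigl(W_q(0)-W_q(z)\bigr). \tag{4}$$
For $q\le p^2$ the left side is zero, because $p^2\mid z$ implies $f_z\equiv f_0\pmod{t^q}$.

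Now let $q=p^3Q$. The range $-Q\le j<Q$ meets each residue class modulo $Q$ exactly twice. So the terms with $j\not\equiv z\pmod Q$ have a sum independent of $z$.

Write $z=z''+Qz'$ with $z''\in\{0,\dots,Q-1\}$ and $z'\in\mathbb Z_p$. For the remaining two terms, $z-j$ equals $Qz'$ or $Q(z'+1)$. Hence
$$W_q(0)-W_q(z)=Q\,\omega(z'),$$
where
$$\omega(y)=p^3+2-\min\bigl(p^3,2p^{v(y)}\bigr)-\min\bigl(p^3,2p^{v(y+1)}\bigr).$$
The function $\omega$ depends only on $y$ modulo $p^3$. It is nonnegative, since one of $y$ and $y+1$ is a unit. Moreover $\omega(0)=0$ and $\omega(p)=p^3-2p>0$.

For $Q=p^{3l+i}$ with $i\in\{0,1,2\}$, we have $z'\equiv\varepsilon_l\,p^{2-i}\pmod{p^3}$. So $\omega(z')=\varepsilon_l\,\omega(p^{2-i})$. Summing (4) against $q^{-N}$ gives the proposition, with
$$\kappa_N=2p^{-3N}\sum_{i=0}^2p^{-(N-1)i}\,\omega(p^{2-i})>0.\qquad∎$$

Let $\mathcal K_B=\{\sum_{l\ge0}\varepsilon_lB^{-l}:\varepsilon_l\in\{0,1\}\}$. Expansion in base $B$ shows that
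$$\text{every number in }[0,B]\text{ is a sum of }B-1\text{ elements of }\mathcal K_B. \tag{5}$$

### 6.3. Proof of Theorem B

Take $N=n_0+10$ and $n=N+1$. By Corollary 3.2(1), every $Z_N(f_z)$ lies in the $\mathbb Q$-span of the $F$-signatures of normal hypersurfaces in $n$ variables. By Proposition 6.2 this span contains $\mathcal K_B$, and by (5) it equals $\mathbb R$. Signatures equal to zero may be discarded, so only strongly $F$-regular rings are needed.

A set that spans $\mathbb R$ over $\mathbb Q$ generates $\mathbb R$ as a field. It therefore contains a transcendence basis, which has the cardinality of the continuum. ∎

### 6.4. Proof of Theorem C

Take $N=n_0+1$ and $n=n_0+2$. Propositions 2.3 and 6.2 give the exact formula
$$e_{\rm HK}(\widehat{f_z})=e_{\rm HK}(\widehat{f_0})-(p^2-1)\,\kappa_N\sum_{l\ge0}\varepsilon_lB^{-l}.$$
By (5), the additive semigroup generated by these positive numbers contains an interval $[a,b]$ with $0<a<b$. So it contains $[ma,mb]$ for every integer $m\ge1$, and hence a half-line $[C,\infty)$.

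Hilbert–Kunz multiplicity is additive on short exact sequences [M83]. Thus $e_{\rm HK}(gh)=e_{\rm HK}(g)+e_{\rm HK}(h)$ for nonzero nonunits $g,h$ of the same power series ring. Every real number $\ge C$ is therefore the multiplicity of a finite product of series $\widehat{f_z}$ in the same $n$ variables.

It remains to make the product reduced. Each $\widehat{f_z}$ is irreducible, since it defines a normal local ring. Consider its images under the automorphisms $\xi\mapsto(1+\zeta^m)\xi$ for $m\ge1$. The difference of two of these images is a unit times a monomial in $\xi$ and $\zeta$, and neither image divides such an element. So the images are pairwise nonassociate, and they all have the same multiplicity. Replacing each factor by a suitable image makes the factors pairwise nonassociate, and their product is then reduced. ∎

## References

- [AL] I. Aberbach and G. Leuschke, *The F-signature and strong F-regularity*, Math. Res. Lett. 10 (2003), 51–56.
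- [Au] T. Austin, *Rational group ring elements with kernels having irrational dimension*, Proc. Lond. Math. Soc. 107 (2013).
- [Br] H. Brenner, *Irrational Hilbert–Kunz multiplicities*, arXiv:1305.5873.
- [Ca] A. Caminata, *The symmetric signature*, arXiv:1606.03309.
- [CZ] A. Caminata and F. Zerman, *Hilbert–Kunz series, F-signature series, and weak p-fractals*, arXiv:2510.19355.
- [DLP] S. Das, S. Landsittel and V. A. Pham, *Transcendental Hilbert–Kunz multiplicities*, arXiv preprint, July 2026.
- [FM] S. Ferenczi and C. Mauduit, *Transcendence of numbers with a low complexity expansion*, J. Number Theory 67 (1997), 146–161.
- [HL] C. Huneke and G. Leuschke, *Two theorems about maximal Cohen–Macaulay modules*, Math. Ann. 324 (2002), 391–404.
- [HM] C. Han and P. Monsky, *Some surprising Hilbert–Kunz functions*, Math. Z. 214 (1993), 119–135.
- [M83] P. Monsky, *The Hilbert–Kunz function*, Math. Ann. 263 (1983), 43–49.
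- [M08] P. Monsky, *Rationality of Hilbert–Kunz multiplicities: a likely counterexample*, Michigan Math. J. 57 (2008), 605–613.
- [Mu] D. Mumford, *Abelian Varieties*, Oxford University Press, 1970.
- [Tr] H. L. Truong, *Monsky's nodal cubic and the arithmetic of Frobenius invariants*, arXiv:2611.30790.
- [Tu] K. Tucker, *F-signature exists*, Invent. Math. 190 (2012), 743–765.
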